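\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{ass}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\uv}{\underline v}
\newcommand{\ov}{\overline v}
\newcommand{\uw}{\underline w}
\newcommand{\uy}{\underline y}
\newcommand{\oy}{\overline y}
\newcommand{\RR}{\mathbb R}

\title{Reputation games with equal discounting:\\ The exact value of a reputation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study repeated games between two equally patient players, one of whom may be committed to a fixed action. Her equilibrium payoffs are known in the limit of a vanishing probability of commitment, and in two special classes of games. We determine them for every prior and every finite stage game satisfying two mild conditions. As the discount factor tends to one, her perfect equilibrium payoffs converge to an interval. Its lower end is given by an explicit system of two ordinary differential equations, which also gives the lowest payoff of her opponent. In the common interest game of Cripps and Thomas, a prior $p$ is worth exactly $1/(1+\log(1/p))$. We also obtain the limit for several commitment types, and the limit for Nash equilibria, which can be strictly lower.
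\end{abstract}

\section{Introduction}

A reputation game is a repeated game in which player 1 is, with probability $p$, a commitment type who plays the same action $a^*$ in every period. Otherwise she is a normal type, who is free to imitate this behavior. The value of her reputation is the lowest payoff of the normal type in any equilibrium. Building on \cite{KW,MR}, Fudenberg and Levine \cite{FL89} showed that a patient player facing short-lived opponents obtains at least her commitment payoff, however small $p$ is. Bounds that do not depend on $p$ also hold against a long-lived opponent who is arbitrarily less patient \cite{Sch,CST}. A survey is given in \cite{MS}.

With a common discount factor, the opponent can afford to test player 1 for a long time, and the prior matters. Cripps and Thomas \cite{CT97} showed that in common interest games player 1 can be held close to her minmax payoff in a perfect equilibrium when $p$ is small. Chan \cite{Chan} extended this to a folk theorem for small $p$, with two exceptional classes of games. In both classes player 1 secures her best payoff for every $p>0$. This was proved by Chan for strictly dominant action games, and by Cripps, Dekel and Pesendorfer \cite{CDP} for games with strictly conflicting interests. Atakan and Ekmekci \cite{AE} obtained further positive results for sequential-move stage games. For the remaining simultaneous-move games, these results leave open what a given prior is worth. To our knowledge, the limit at a fixed $p$ has not been determined even in the example of \cite{CT97}.

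In the present paper, we compute this limit. Our first main result, Theorem~\ref{thm:main}, states that the normal type's equilibrium payoffs converge to an interval $[v(q),\ov]$, where $q=(1-p)/p$ and $\ov$ is her best feasible and individually rational payoff. The function $v$ is the first component of the solution $(v,s)$ of a planar differential equation. The second component describes the lowest equilibrium payoff of player 2. The two have to be found together. How long player 2 can be made to resist depends on how severely he can be punished, and his worst punishment depends on how low player 1's payoff can be.

The equation shows how the earlier results fit together. Its solution is constant precisely under strictly conflicting interests. Otherwise the value of the reputation exceeds the folk theorem level by at most $O(1/\log(1/p))$, and this bound is attained in the game of \cite{CT97}. In the product choice game the reputation is worthless unless $p>3/4$. Theorem~\ref{thm:many} gives the value for any set of pure commitment actions, and Theorem~\ref{thm:nash} gives it for Nash equilibria.

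The closest general characterization is due to P\k{e}ski \cite{P08,P14}, following \cite{CT03}. It concerns types with different payoff functions and, in \cite{P14}, assumes an open set of belief-free equilibrium payoffs. It builds the equilibrium set from pooling and revealing moves, leads to differential equations in examples, and shows that Nash and sequential equilibria have the same limit payoffs. A commitment type falls outside this assumption, and the last conclusion fails for it: in the game of \cite{CT97}, the Nash value is $p$ and the perfect value is $1/(1+\log(1/p))$.

Our construction combines pooling and revealing moves with the device of \cite{CT97}, in which player 2 is disciplined by a revelation that may occur in the very period in which he deviates. The lower bound proceeds by induction on the belief, as in \cite{CDP,AE}, but loses nothing to first order at each step. Continuation payoffs serve as state variables, as in \cite{APS}. Locating the boundary of the attainable continuation payoffs by differential equations is a technique used in \cite{San} for repeated games and in \cite{CWY,AEH} for contracts with hidden types.

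\paragraph{Outline.} Sections~\ref{s:setup} and~\ref{s:problem} describe the stage game and the reputation problem. Section~\ref{s:value} introduces the differential equation and states the main theorem. Section~\ref{s:ext} treats several commitment types and Nash equilibria, and Section~\ref{s:ex} contains the small-prior bound and examples. The longer proofs are in the Appendix.

\section{Game-theoretic setup}\label{s:setup}

Players 1 and 2 have finite action sets $A$ and $B$ and payoff functions $u$ and $g$. We normalize both mixed minmax payoffs to zero:
\[
\min_{\beta\in\Delta(B)}\max_{a\in A}u(a,\beta)=\min_{\alpha\in\Delta(A)}\max_{b\in B}g(\alpha,b)=0 .
\]
Let $V\subset\RR^2$ be the convex hull of the payoff pairs, and let $V^*:=V\cap\RR_+^2$. The following assumption is in force throughout.

\begin{ass}\label{ass}
(i) $V$ contains a point with both coordinates positive. (ii) The maximum of $u$ over $A\times B$ is attained at a single action profile.
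\end{ass}

Condition (i) is the usual hypothesis of the folk theorem, and it implies $|A|\ge2$. Condition (ii) is generic, and matters only when the commitment payoff is the best that player 1 can get.

Let $[\uv,\ov]$ be the projection of $V^*$ on the first axis, and let $\uw$ be the smallest second coordinate in $V^*$. On the projection of $V$, set
\[
\oy(x):=\max\{y:(x,y)\in V\},\qquad \uy(x):=\max\bigl\{0,\min\{y:(x,y)\in V\}\bigr\}.
\]
These functions are piecewise affine, $\oy$ is concave and $\uy$ is convex. For $x\in[\uv,\ov]$, the section of $V^*$ at $x$ is $[\uy(x),\oy(x)]$.

The game is repeated infinitely often. Each period starts with a public signal, uniform on $[0,1]$. The players then move simultaneously and observe the realized actions. Both maximize the discounted average payoff with discount factor $\delta$, and we write $h:=1-\delta$. Let $E^0_\delta$ be the set of subgame perfect payoff pairs under complete information.

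\begin{lemma}\label{lem:geo}
(i) On $\{x\ge0\}$, the function $\uy$ is nondecreasing, is strictly increasing where it is positive, and satisfies $\uy\ge\uy(\uv)=\uw$.

(ii) $E^0_\delta$ is a convex subset of $V^*$ and converges to $V^*$ in Hausdorff distance as $\delta\to1$.
\end{lemma}

In particular, we can fix punishments $\pi_\delta\in E^0_\delta$ with $\pi_\delta\to(\uv,\uw)$. Moreover, by convexity, for $\delta$ near one the set $E^0_\delta$ contains points $(\xi,\uy(\xi)+o(1))$ and $(\xi,\oy(\xi)+o(1))$, uniformly for $\xi$ in a compact subset of $(\uv,\ov)$.

\section{The reputation problem}\label{s:problem}

\subsection{Types and equilibria}

With probability $p\in(0,1)$, player 1 is a commitment type who always plays $a^*\in A$. We write $u_b:=u(a^*,b)$ and $g_b:=g(a^*,b)$, and set
\[
g^*:=\max_b g_b\ge0,\qquad v^*:=\min\{u_b:g_b=g^*\},\qquad \Lambda:=g^*-\min_bg_b .
\]
Thus $v^*$ is the commitment payoff. Let $b^*$ be a best reply to $a^*$ with $u_{b^*}=v^*$.

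Beliefs are recorded by the odds $q=(1-p)/p$ of the normal type. If the normal type uses the mixed action $\alpha$ and $a^*$ is observed, the odds become $q\alpha(a^*)$, whatever player 2 did. Any other action \emph{reveals} the normal type forever. A \emph{perfect equilibrium}, or simply an equilibrium, is a strategy profile that is sequentially rational under these beliefs.

Consider an equilibrium at odds $q>0$. Let $x$ be the normal type's payoff, and let $w^C$ and $w^N$ be player 2's payoffs against the commitment type and the normal type. We measure his payoff by the \emph{surplus}
\[
S:=w^C+qw^N-g^*,
\]
so that his expected payoff is $(g^*+S)/(1+q)$. Let $E_\delta(q)$ be the set of equilibrium pairs $(x,S)$. It is convex, by public randomization. If both types play $a^*$ and player 2 plays $b$, the flow of surplus is
\[
P_b(q):=(1+q)g_b-g^*.
\]
We call $(u_b,P_b(q))$ a \emph{pooling point}.

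The case of interest is $v^*>\uv$. Then $(v^*,g^*)\in V^*$. Since $\min_bu_b\le0$, some $b$ has $u_b<v^*$, and no such $b$ is a best reply to $a^*$. Hence $\Lambda>0$ and
\[
\lambda_0:=\min_{b:\,u_b<v^*}\frac{g^*-g_b}{v^*-u_b}>0 .
\]
By Lemma~\ref{lem:geo}(i) and $\uy(v^*)\le g^*$, we also have in this case
\begin{equation}\label{eq:gw}
g^*>0\quad\Longrightarrow\quad \uw<g^* .
\end{equation}

\subsection{Reduction to one-period relations}

When $v^*>\uv$, we use the bookkeeping convention $E_\delta(0):=[v^*,\ov]\times\{0\}$. The letter $M$ denotes a constant that depends only on the stage game.

\begin{lemma}\label{lem:step}
Let $q>0$.

(a) Every $(x,S)\in E_\delta(q)$ satisfies $x\ge0$, $\ \uv-Mh\le x\le\ov+Mh$, and $S\ge-Mhq$.

(b) If $v^*>\uv$, every point of $E_\delta(q)$ is an average of points $(x,S)\in E_\delta(q)$ of the following form. There are $q'\in[0,q]$, $m:=q-q'$, $\beta\in\Delta(B)$, $y\in\RR$ and $(x',S'),(x'',S'')\in E_\delta(q')$ such that
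\begin{align}
&S=h\textstyle\sum_b\beta_bP_b(q')+\delta S'+my,\label{eq:S}\\
&|x-x'|\le Mh,\quad\text{and}\quad x=h\textstyle\sum_b\beta_bu_b+\delta x'\ \text{ if }q'>0,\label{eq:x}\\
&\uy(x)-Mh\le y\le\oy(x)\ \text{ if }m>0,\label{eq:y}\\
&S\ge hq'g^*+\delta S''+m(\uw-Mh).\label{eq:dev}
\end{align}
\end{lemma}

Here $m$ is the mass of normal types who reveal themselves in the current period, and $y$ is player 2's payoff against them. Inequality \eqref{eq:dev} says that he does not gain by deviating to $b^*$.

\section{The value of a reputation}\label{s:value}

\subsection{Description of the lowest payoffs}

Assume $v^*>\uv$, and define
\[
\theta(q,s):=\frac{qg^*-s}{(1+q)\Lambda},\qquad
\lambda(q,v,s):=\min_{b:\,u_b<v}\frac{s-P_b(q)}{v-u_b}.
\]
We consider the system
\begin{equation}\label{eq:ode}
\boxed{\;s'=\uw+\theta(q,s)\bigl(\uy(v)-\uw\bigr),\qquad
v'=-\frac{\oy(v)-s'}{\lambda(q,v,s)}\;}
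\end{equation}
with $v(0)=v^*$ and $s(0)=0$, where primes denote right derivatives in $q$.

\begin{lemma}\label{lem:ode}
The system \eqref{eq:ode} has a unique continuous solution with $v$ nonincreasing and $\lambda>0$, up to the first time $\bar q\in(0,\infty]$ at which $v=\uv$. On $[0,\bar q)$ we have $0\le\theta<1$ and $\lambda\ge\lambda_0$.
\end{lemma}

For $q\ge\bar q$ we put $v(q):=\uv$ and $s(q):=s(\bar q)+(q-\bar q)\uw$. We say that $a^*$ is \emph{dominant} if $v^*=\max u$ and $u(a^*,b)>u(a,b)$ for all $a\ne a^*$ and all $b$.

\begin{theorem}\label{thm:main}
Assume that $v^*>\uv$ and that $a^*$ is not dominant. Fix $p\in(0,1)$ and let $q=(1-p)/p$. As $\delta\to1$:
\begin{enumerate}
\item[(a)] the set of perfect equilibrium payoffs of the normal type converges to $[v(q),\ov]$ in Hausdorff distance;
\item[(b)] the infimum of player 2's perfect equilibrium payoffs converges to $p\,(g^*+s(q))$.
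\end{enumerate}
Both lower bounds are approached by a single family of equilibria.
\end{theorem}

The two cases left out have simple answers. The second is Chan's result \cite{Chan}, of which we include a short proof.

\begin{proposition}\label{prop:deg}
Fix $q>0$. (i) If $v^*\le\uv$, the set of perfect equilibrium payoffs of the normal type converges to $[\uv,\ov]$. (ii) If $a^*$ is dominant, she receives $\ov$ in every perfect equilibrium.
\end{proposition}

\begin{remark}
Theorem~\ref{thm:main} gives the payoff interval of the normal type and the least payoff pair. It does not describe the whole two-dimensional payoff set. Mixed or history-dependent commitment types and imperfect monitoring are not considered.
\end{remark}

\subsection{Interpretation of Theorem~\ref{thm:main}}

The following discussion is informal. Build an equilibrium backwards in time, so that the odds increase. A period of pooling moves the pair $(x,S)$ towards a pooling point. Revelation by a mass $dq$ leaves $x$ unchanged, because the normal type must be indifferent, and adds $y\,dq$ to $S$ for some $y\in[\uy(x),\oy(x)]$.

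At the lowest surplus $s$, player 2 cannot be threatened with a worse equilibrium at the same odds. He can still be made to play his worst reply to $a^*$ if the normal type may reveal herself in the same period, and then gives him $\uy(v)$ if he conformed and $\uw$ if he did not. This requires revelation at the rate $(1+q)\Lambda/(\uy(v)-\uw)$ per unit of time. Balancing what he gains from revelation against what he loses from the bad reply gives the equation for $s$.

To lower player 1's payoff, revelation should instead be as generous to player 2 as possible. It lifts him by $(\oy(v)-s')\,dq$ above his lowest surplus. This slack is then spent on an action that hurts player 1, and the cheapest such action costs $\lambda$ units of surplus per unit of her payoff. This gives the equation for $v$. The lower bound in the theorem says that no other timing or randomization does better.

\section{Several types and Nash equilibria}\label{s:ext}

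For $a\in A$, let $\varphi_a(q)$ be the value of a reputation for $a$ at odds $q\ge0$. That is, taking $a^*=a$, we put $\varphi_a\equiv\uv$ if $v^*\le\uv$, $\varphi_a\equiv\ov$ if $a$ is dominant, and $\varphi_a=v$ otherwise. Each $\varphi_a$ is continuous and nonincreasing.

\begin{theorem}\label{thm:many}
Let $C\subset A$ be nonempty. Suppose that player 1 is committed to $a\in C$ with probability $p_a>0$, and is normal with probability $p_N=1-\sum_{a\in C}p_a>0$. As $\delta\to1$, the set of perfect equilibrium payoffs of the normal type converges to $[\varphi,\ov]$, where
\[
\varphi:=\min\Bigl\{\max_{a\in C}\varphi_a(q_a)\ :\ q_a\ge0,\ \sum_{a\in C}p_aq_a=p_N\Bigr\}.
\]
\end{theorem}

We now return to a single commitment type. In a Nash equilibrium the normal type can threaten to minmax player 2, so the equation for $s$ disappears.

\begin{theorem}\label{thm:nash}
Assume $v^*>\uv$. Let $v_N$ solve $v_N'=-\oy(v_N)/\lambda(q,v_N,0)$ with $v_N(0)=v^*$, stopped when it reaches $\uv$. For every $q>0$, the set of Nash equilibrium payoffs of the normal type converges to $[v_N(q),\ov]$ as $\delta\to1$.
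\end{theorem}

\section{Small priors and examples}\label{s:ex}

\begin{corollary}\label{cor}
Under the hypotheses of Theorem~\ref{thm:main}, let $\kappa:=(\oy(v^*)-\uw)/\Lambda\ge0$. Then
\begin{equation}\label{eq:rate}
v(q)-\uv\le\frac{v^*-\uv}{1+\kappa\log(1/p)}.
\end{equation}
We have $\kappa=0$ if and only if interests are strictly conflicting, meaning that $v^*=\ov$ and $\oy(\ov)=0$. In that case $v\equiv\ov$. If $\kappa>0$, $\oy(\uv)>\uw$ and $\min_bu_b<\uv$, then $v(q)=\uv$ for all sufficiently small $p>0$.
\end{corollary}

\begin{proof}
Let $b$ minimize $u_b$, so that $u_b\le0\le\uv$. On $[0,\bar q)$ we have
\[
s-P_b(q)\le(1-\theta)(1+q)\Lambda,\qquad \oy(v)-s'\ge(1-\theta)(\oy(v)-\uw).
\]
Therefore
\begin{equation}\label{eq:ineq}
-(1+q)v'\ge(\oy(v)-\uw)(v-u_b)/\Lambda .
\end{equation}
By concavity of $\oy$, the right-hand side is at least $\kappa(v-\uv)^2/(v^*-\uv)$. Integrating in the variable $\log(1+q)=\log(1/p)$ gives \eqref{eq:rate}. Under the conditions of the last statement, the right-hand side of \eqref{eq:ineq} is bounded away from zero, so $\bar q<\infty$.

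If $\kappa=0$, then $g^*\le\oy(v^*)=\uw$, so $g^*=\uw=\oy(v^*)=0$ by \eqref{eq:gw}. The concave function $\oy$ is nonnegative and not identically zero on $[\uv,\ov]$, so $v^*=\ov$. The converse is immediate, and $(v,s)\equiv(\ov,0)$ then solves \eqref{eq:ode}.
\end{proof}

In the examples, $a^*$ is the first row.

\begin{example}[Common interests]
The game of \cite{CT97} is
\[
\begin{pmatrix}1,1&0,0\\0,0&0,0\end{pmatrix}.
\]
Here $\uv=\uw=0$, $\uy(x)=\oy(x)=x$, $\lambda=(1+s)/v$ and $1-\theta=(1+s)/(1+q)$. The equation for $v$ becomes $v'=-v^2/(1+q)$, and the Nash equation is $v_N'=-v_N^2$. Hence
\[
v=\frac1{1+\log(1/p)},\qquad v_N=p .
\]
Thus \eqref{eq:rate} holds with equality. A prior of one percent guarantees about $0.178$ in perfect equilibrium, but only $0.01$ in Nash equilibrium.
\end{example}

\begin{example}[Product choice]
Suppose that $B=\{b^*,b\}$ and $\uy(v^*)=0$. Then $s\equiv0$, and for $q<\bar q$ the system integrates to
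\[
\int_{v}^{v^*}\frac{dx}{(x-u_b)\,\oy(x)}=\int_0^q\frac{dr}{\Lambda-rg_b}.
\]
In the product choice game
\[
\begin{pmatrix}1,2&-1,1\\2,-1&0,0\end{pmatrix}
\]
we have $v^*=1$, $\uv=0$ and $\oy(x)=(3+x)/2$ on $[0,1]$. The formula gives $v=\max\{0,4p-3\}$.
\end{example}

\appendix
\section{Appendix}

\subsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:geo}]
Let $\alpha^\circ$ and $\beta^\circ$ be the minmaxing mixed actions. The payoff pair of $(\alpha^\circ,\beta^\circ)$ has no positive coordinate. So the convex nonnegative function $\uy$ vanishes at some point $x\le0$. This gives the monotonicity claims and $\uw=\uy(\uv)$. If $\uv>0$, the sections of $V$ at $x\in[0,\uv)$ lie below the axis, so $\uy=0$ on $[0,\uv]$. This proves (i).

Convexity and the inclusion in (ii) are standard. If $V$ has an interior point, every point of $V$ with positive coordinates belongs to $E^0_\delta$ for $\delta$ near one, also when mixed actions are unobservable \cite[Theorem~5]{FM}. Convergence then follows by convexity.

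Otherwise $V$ is a segment with positive slope, and we can measure both payoffs by $u$. Fix $x\in(\uv,\ov)$. The functions $\rho(a):=x-u(a,\beta^\circ)$ and $\sigma(b):=x-u(\alpha^\circ,b)$ are positive, and have the same mean $c$ under $(\alpha^\circ,\beta^\circ)$. Play $(\alpha^\circ,\beta^\circ)$, with continuation payoff $x+h\rho(a)\sigma(b)/(\delta c)$ after $(a,b)$. Then every action of either player yields $x$. Since $\ov=\max u$ is a stage Nash payoff, $[x,\ov]$ is self-generating \cite{APS} for $\delta$ near one.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
(a) Myopic best replies give the normal type at least $0$. Player 2 can play $b^*$ until player 1 is revealed, and myopic best replies afterwards. This yields $g^*$ against the commitment type and at least $-Mh$ against the normal type, so $S\ge-Mhq$. As $w^C\le g^*$, it follows that $w^N\ge-Mh$. Mixing $(x,w^N)\in V$ with the point of Assumption~\ref{ass}(i), with weight $O(h)$ on the latter, gives a point of $V^*$. This proves the bounds on $x$.

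(b) Condition on the first public signal. Let $\alpha$ and $\beta$ be the first mixed actions, and put $q':=q\alpha(a^*)$. If $q'>0$, let $(x',S')$ be the $\beta$-average of the continuation pairs after $(a^*,b)$, and let $(x'',S'')$ be the continuation pair after $(a^*,b^*)$. Then \eqref{eq:x} holds because $a^*$ is optimal for the normal type. If $q'=0$, player 2 best replies to $a^*$ from the next period on, for as long as $a^*$ is played. So $S'=S''=0$ and $x\ge v^*-O(h)$, and we take for $x'=x''$ the point of $[v^*,\ov]$ closest to $x$.

If $m>0$, let $y$ be player 2's total payoff conditional on revelation in the first period. Then \eqref{eq:S} is the decomposition of his payoff. Every revealing action in the support of $\alpha$ gives the normal type $x$, so $(x,y)\in V$. Continuation payoffs after revelation lie in $V^*$, so $y\ge-Mh$. This gives \eqref{eq:y}. Finally, after a deviation to $b^*$ and a revelation, player 2 continues with at least $\uw$, which gives \eqref{eq:dev}.
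\end{proof}

\paragraph{Phases.} List $v^*$, $\uv$ and the values $u_b$ between them as $v^*=\nu_0>\dots>\nu_n=\uv$. For $k<n$, the set $B_k:=\{b:u_b\le\nu_{k+1}\}$ is nonempty. Let
\[
O_k:=\{(q,v,s):\ q>-1,\ v>\nu_{k+1},\ s>P_b(q)\text{ for all }b\in B_k\}.
\]
Extend $\uy$ and $\oy$ to Lipschitz functions on $\RR$. On the open set $O_k$, let $F=(1,F_v,F_s)$ be the vector field of \eqref{eq:ode}, with the minimum in $\lambda$ taken over $B_k$. It is locally Lipschitz, and it is the field of \eqref{eq:ode} when $v\le\nu_k$. Since $s-\min_bP_b(q)=(1-\theta)(1+q)\Lambda$, on $O_k\cap\{v\le\nu_k\}$ we have
\begin{equation}\label{eq:sign}
\theta<1,\qquad F_s\le\uy(v)\le\oy(v),\qquad F_v\le0 .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:ode}]
Suppose that the solution reaches $v=\nu_k$ with $\lambda\ge\lambda_0$ and $s\le qg^*$. This holds for $k=0$. Solve the equation in $O_k$. By \eqref{eq:sign}, $v$ is nonincreasing and $s'\le\uy(v^*)\le g^*$, so $\theta\in[0,1)$. Along the solution $\lambda$ is locally Lipschitz. For almost every $q$, and $b$ attaining the minimum,
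\[
\lambda'=\frac{s'-g_b-\lambda v'}{v-u_b}=\frac{\oy(v)-g_b}{v-u_b}\ge\frac{g^*-g_b}{v^*-u_b}>0,
\]
because the chord from $(u_b,g_b)$ to $(v^*,g^*)$ lies in $V$. Thus $\lambda\ge\lambda_0$, the derivatives of $v$ and $s$ are bounded, and $s-P_b(q)\ge\lambda_0(v-u_b)$ for $b\in B_k$. So the solution stays in $O_k$ forever, or until $v=\nu_{k+1}$. In the second case these inequalities persist by continuity, and the next phase starts unless $k+1=n$. Uniqueness holds phase by phase.
\end{proof}

Both halves of the proof of Theorem~\ref{thm:main} use the following invariance theorem.

\medskip\noindent\textbf{Theorem} (Nagumo \cite{Nag}, Brezis \cite{Bre})\textbf{.} \emph{Let $F$ be a locally Lipschitz vector field on an open set $O\subset\RR^d$, and let $\mathcal C\subset O$ be relatively closed. Suppose that $\operatorname{dist}(z+\Delta F(z),\mathcal C)=o(\Delta)$ as $\Delta\downarrow0$, for each $z\in\mathcal C$. Then every solution of $z'=F(z)$ that starts in $\mathcal C$ stays in $\mathcal C$ for as long as it stays in $O$.}

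\subsection{Proof of Theorem~\ref{thm:main}: the lower bound}\label{a:lower}

Here $o(1)$ tends to zero as $\delta\to1$, uniformly over the odds and equilibria under consideration. Call $z=(r,v,s)$ a \emph{barrier} if $r\ge0$, $\uv<v\le v^*$, $s\le rg^*$, and for some $\mu>0$ the line $T(x):=s+\mu(x-v)$ satisfies
\begin{align}
P_b(r)&\le T(u_b)\quad\text{for all }b\in B,\tag{B1}\\
S+(r-q)\oy(x)&\le T(x)+o(1),\tag{B2}\\
S+(r-q)\uy(x)&\ge s-o(1),\tag{B3}
\end{align}
where (B2) and (B3) are required for all $q\in[0,r]$ and $(x,S)\in E_\delta(q)$. The point $(0,v^*,0)$ is a barrier, with $\mu=\lambda_0$. We show that the set $K$ of barriers is invariant under \eqref{eq:ode}.

\medskip\noindent\emph{Step 1: Choice of the slope.}
By Lemma~\ref{lem:step}(a), $\uy(x)\le\oy(x)+O(h)$. So (B2) and (B3) imply
\begin{equation}\label{eq:tip}
x\ge v-o(1)\qquad\text{for all }q\le r\text{ and }(x,S)\in E_\delta(q).
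\end{equation}
By (B1), $\mu\le\lambda:=\lambda(z)$. Raising $\mu$ to $\lambda$ preserves (B1), and it preserves (B2) by \eqref{eq:tip}. From now on $\mu=\lambda$. If $b$ attains the minimum in $\lambda$, then $T(u_b)=P_b(r)$, while $T(v^*)\ge P_{b^*}(r)$. Hence
\[
\lambda\ge(1+r)\frac{g^*-g_b}{v^*-u_b}\ge\lambda_0 .
\]
Since $P_b(r)<s\le rg^*$, we also have $\theta:=\theta(r,s)\in[0,1)$.

\medskip\noindent\emph{Step 2: Propagation of the upper line.}
Fix $\Delta>0$. Let $\ell\ge\oy$ be affine with $\ell(v)=\oy(v)$, and with slope $\ell'$ bounded by the Lipschitz constant of $\oy$. Put $T_q:=T+(q-r)\ell$. Since $g_b\le\ell(u_b)$, (B1) gives
\begin{equation}\label{eq:pool}
P_b(q)\le T_q(u_b)\qquad\text{for all }b\in B\text{ and }q\ge r .
\end{equation}
Let $e_\delta$ be the supremum of $S-T_q(x)$ over $q\in(r,r+\Delta]$ and $(x,S)\in E_\delta(q)$. It is finite. As $T_q$ is affine, it suffices to consider the points in Lemma~\ref{lem:step}(b).

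If $q'\le r$, then \eqref{eq:S}--\eqref{eq:y} and (B2) give
\[
S\le S'+(r-q')\oy(x')+(q-r)\ell(x)+O(h)\le T_q(x)+o(1).
\]
If $q'>r$, then \eqref{eq:S}--\eqref{eq:y} and \eqref{eq:pool} give
\[
S\le h\sum_b\beta_bT_{q'}(u_b)+\delta\bigl(T_{q'}(x')+e_\delta\bigr)+m\ell(x)=T_q(x)+\delta e_\delta .
\]
Thus $e_\delta\le\max\{o(1),\delta e_\delta\}$, and so $e_\delta\le o(1)$. Together with (B2) and $\oy\le\ell$, this yields
\begin{equation}\label{eq:U}
S+(r+\Delta-q)\oy(x)\le T_{r+\Delta}(x)+o(1)\qquad\text{for all }q\le r+\Delta .
\end{equation}

\medskip\noindent\emph{Step 3: Propagation of the lowest surplus.}
Let $\hat v\in[\uv,v]$ be such that $x\ge\hat v-o(1)$ at all odds $q\le r+\Delta$. Let $0\le\hat\theta\le\theta/(1+\Delta)$, and put
\[
f:=\uw+\hat\theta\bigl(\uy(\hat v)-\uw\bigr)\le\uy(\hat v)\le g^* .
\]
We claim that
\begin{equation}\label{eq:L}
S+(r+\Delta-q)\uy(x)\ge s+\Delta f-o(1)\qquad\text{for all }q\le r+\Delta .
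\end{equation}
Since $\uy(x)\ge\uy(\hat v)-o(1)$, this follows from (B3) when $q\le r$. For $q>r$ it suffices to show that $S\ge s+(q-r)f-o(1)$.

For $q'\in[r,r+\Delta]$ we have $\hat\theta(1+q')\Lambda\le\theta(1+r)\Lambda=rg^*-s$. Hence
\begin{equation}\label{eq:flow}
q'g^*-\hat\theta(1+q')\Lambda\ge s+(q'-r)f .
\end{equation}
By \eqref{eq:y}, we can choose $f_\delta\le f$ with $f_\delta\to f$ such that
\[
\hat\theta y+(1-\hat\theta)(\uw-Mh)\ge f_\delta\qquad\text{whenever }m>0 .
\]
Now let $e_\delta$ be the supremum of $s+(q-r)f_\delta-S$ over $q\in(r,r+\Delta]$ and $(x,S)\in E_\delta(q)$. Again it suffices to consider the points in Lemma~\ref{lem:step}(b).

If $q'\le r$, then \eqref{eq:S}--\eqref{eq:y} and (B3) give
\[
S\ge S'+(r-q')\uy(x')+(q-r)\uy(x)-O(h)\ge s+(q-r)f-o(1).
\]
If $q'>r$, add $\hat\theta$ times \eqref{eq:S} to $1-\hat\theta$ times \eqref{eq:dev}. Using $P_b(q')\ge q'g^*-(1+q')\Lambda$ and then \eqref{eq:flow}, we get
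\begin{align*}
S&\ge h\bigl[q'g^*-\hat\theta(1+q')\Lambda\bigr]+\delta\bigl[s+(q'-r)f_\delta-e_\delta\bigr]+mf_\delta\\
&\ge s+(q-r)f_\delta-\delta e_\delta .
\end{align*}
As in Step 2, $e_\delta\le o(1)$. This proves \eqref{eq:L}.

\medskip\noindent\emph{Step 4: An Euler step.}
Let $\Delta$ be small, depending only on the game and on a positive lower bound for $v-\uv$. Then $T_{r+\Delta}$ has slope $\lambda+\Delta\ell'\ge\lambda_0/2$, and it takes the value $s+\Delta f$ at
\[
v^+:=v-\Delta\,\frac{\oy(v)-f}{\lambda+\Delta\ell'}\in(\uv,v].
\]
By \eqref{eq:pool}, \eqref{eq:U}, \eqref{eq:L} and $f\le g^*$, the point $z^+:=(r+\Delta,v^+,s+\Delta f)$ is a barrier.

We apply this twice. The choice $\hat v=\uv$, $\hat\theta=0$ is allowed by Lemma~\ref{lem:step}(a). By \eqref{eq:tip} for the resulting barrier, $x\ge v-M\Delta-o(1)$ at all odds up to $r+\Delta$. We may therefore take $\hat v=v-M\Delta$ and $\hat\theta=\theta/(1+\Delta)$. Then $f=F_s(z)+O(\Delta)$, and we obtain a barrier
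\begin{equation}\label{eq:euler}
z^+=z+\Delta F(z)+O(\Delta^2),\qquad v^+\le v .
\end{equation}
Both $F(z)$ and the constant in $O(\Delta^2)$ are bounded uniformly over $K$, by Step 1.

\medskip\noindent\emph{Step 5: Conclusion.}
The set $K$ is relatively closed in $\{v>\uv\}$. Indeed, let barriers $z_j=(r_j,v_j,s_j)$ converge to $z=(r,v,s)$ with $v>\uv$. By \eqref{eq:euler}, those with $r_j<r$ can be replaced by barriers with first coordinate $r$ without changing the limit. So we may assume $r_j\ge r$. The slopes $\lambda(z_j)$ are at least $\lambda_0$, and are bounded because $v>\min_bu_b$. Along a subsequence they converge, and (B1)--(B3) pass to the limit.

Apply the invariance theorem to $K\cap O_k\cap\{v\le\nu_k\}$, phase by phase, using \eqref{eq:euler}. It follows that $(r,v(r),s(r))\in K$ for all $r<\bar q$. By \eqref{eq:tip}, Lemma~\ref{lem:step}(a) and the continuity of $v$,
\begin{equation}\label{eq:unif}
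x\ge v(q)-o(1),\qquad\text{uniformly for $q$ in bounded sets.}
\end{equation}
For $q<\bar q$, (B3) with $r=q$ gives $S\ge s(q)-o(1)$. For $q\ge\bar q$, the same bound follows from Step 3 with $\hat v=\uv$, $\hat\theta=0$ and $\Delta=q-r$, by letting $r\uparrow\bar q$. Finally, $x\le\ov+Mh$ by Lemma~\ref{lem:step}(a).\qed

\subsection{Proof of Theorem~\ref{thm:main}: construction of equilibria}\label{a:constr}

Let $K'$ be the set of limits, as $\delta\to1$, of families $(q_\delta,x_\delta,S_\delta)$ with $q_\delta>0$ and $(x_\delta,S_\delta)\in E_\delta(q_\delta)$. It is closed, by a diagonal argument. Throughout, $\delta$ is close to one.

The \emph{pooling equilibrium} plays $(a^*,b^*)$ forever, ignores deviations by player 2, and follows a deviation by player 1 with $\pi_\delta$. It is an equilibrium because $v^*>\uv$. Hence $(v^*,qg^*)\in E_\delta(q)$ for $q>0$, and $(0,v^*,0)\in K'$.

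\medskip\noindent\emph{Step 1: Adding one period.}
Take $(x',S')\in E_\delta(q')$, with $q'>0$ and $x'-\uv$ bounded below by a positive constant. Take $m\ge0$, $a'\ne a^*$ and $b\in B$. At odds $q=q'+m$, let the normal type play $a'$ with probability $m/q$ and $a^*$ otherwise, and let player 2 play $b$. With $\tilde b$ denoting any action other than $b$, play continues with
\begin{itemize}
\item $(x',S')$ after $(a^*,b)$, and some $(\tilde x,\tilde S)\in E_\delta(q')$ after $(a^*,\tilde b)$;
\item if $m>0$, some $(\xi,y)\in E^0_\delta$ after $(a',b)$, where $\xi=x'+h(u_b-u(a',b))/\delta$, and some $(\tilde\xi,\tilde y)\in E^0_\delta$ after $(a',\tilde b)$;
\item $\pi_\delta$ in all other cases.
\end{itemize}
If $m>0$, the choice of $\xi$ makes the normal type indifferent between $a^*$ and $a'$. Her other actions are strictly worse. So this is an equilibrium provided that, for all $\tilde b$,
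\begin{equation}\label{eq:IC}
h\bigl[(1+q')(g_{\tilde b}-g_b)+m\bigl(g(a',\tilde b)-g(a',b)\bigr)\bigr]\le\delta\bigl[S'-\tilde S+m(y-\tilde y)\bigr].
\end{equation}
Its payoffs are
\begin{equation}\label{eq:pay}
x=hu_b+\delta x',\qquad S=hP_b(q')+\delta S'+m\bigl(hg(a',b)+\delta y\bigr).
\end{equation}
We use three versions of this step.
\begin{itemize}
\item[(R)] \emph{Revelation.} The action $b$ is a best reply to the mixture of $a^*$ and $a'$ with weights $1+q'$ and $m$, and continuations do not depend on player 2's action. Then \eqref{eq:IC} holds. If $x'$ lies in a compact subset of $(\uv,\ov)$, we obtain $(x',S'+m\oy(x'))$ or $(x',S'+m\uy(x'))$, up to $o(1)$, at odds exactly $q'+m$.
\item[(P)] \emph{Pooling.} Here $m=0$, and \eqref{eq:IC} holds if $S'-\tilde S$ is bounded below by a positive constant. The pair moves a fraction $h$ of the way to $(u_b,P_b(q'))$.
\item[(T)] \emph{Testing}, as in \cite{CT97}. Here $m=(c+o(1))h$ for a constant $c>0$, $(\tilde x,\tilde S)=(x',S')$ and $(\tilde\xi,\tilde y)=\pi_\delta$. Then \eqref{eq:IC} holds if $c(y-\uw)-(1+q')\Lambda$ is bounded below by a positive constant.
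\end{itemize}

Now fix $z=(r,v,s)\in K'\cap O_k$ with $v\le\nu_k$ and $v<\ov$, and equilibria $(r_\delta,v_\delta,s_\delta)\to z$. In Steps 2 and 3, $F_v$, $F_s$, $\theta$ and $\lambda$ are evaluated at $z$, and constants may depend on $z$.

\medskip\noindent\emph{Step 2: A punishment for player 2.}
We claim that for every $\eta>0$ and all small $\Delta>0$, there are equilibria at odds exactly $r+\Delta$ with surplus
\begin{equation}\label{eq:threat}
\tilde S\le s+\Delta(F_s+\eta)+o(1).
\end{equation}
If $\uy(v)=\uw$, then $F_s=\uy(v)$ and (R) suffices.

Otherwise fix $c>c_0:=(1+r)\Lambda/(\uy(v)-\uw)$, and let $b$ minimize $g_b$. Starting from $(r_\delta,v_\delta,s_\delta)$, apply (T) $N:=\lfloor\Delta/(ch)\rfloor$ times, with $m=(r+\Delta-r_\delta)/N$ and $y=\uy(\xi)+o(1)$. Each step moves the triple by $O(h)$, so it stays within $O(\Delta)+o(1)$ of $z$. For small $\Delta$, the required continuations therefore exist and the condition in (T) holds at every step.

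By \eqref{eq:pay}, each step adds $m\uy(v)-h(s-P_b(r))$ to the surplus, up to an error $h(O(\Delta)+o(1))$. Since $s-P_b(r)=(1-\theta)(1+r)\Lambda$, the final surplus is
\[
s+\Delta\Bigl[\uy(v)-\frac{(1-\theta)(1+r)\Lambda}{c}\Bigr]+O(\Delta^2)+o(1).
\]
At $c=c_0$ the bracket equals $F_s$. Taking $c$ close to $c_0$ proves \eqref{eq:threat}.

\medskip\noindent\emph{Step 3: Tangency.}
By (R), there are equilibria at odds exactly $r+\Delta$ whose payoffs tend to $(v,s+\Delta\oy(v))$. If $\oy(v)=F_s$, this shows that $z+\Delta F(z)\in K'$.

Otherwise $\oy(v)>F_s$ by \eqref{eq:sign}. Take $\eta>0$ with $F_s+2\eta<\oy(v)$, and let $b$ attain the minimum in $\lambda$. Then $P_b(r)<s$. For small $\Delta$, the segment from $(v,s+\Delta\oy(v))$ to $(u_b,P_b(r+\Delta))$ reaches the height $s+\Delta(F_s+2\eta)$ at a fraction
\[
t=\Delta\,\frac{\oy(v)-F_s-2\eta}{s-P_b(r)}+O(\Delta^2)
\]
of its length. Apply (P) $N$ times, where $\delta^N\to1-t$, with the punishment \eqref{eq:threat}. At each step $S'-\tilde S\ge\Delta\eta-o(1)$, and $x'$ stays away from $\uv$. So $K'$ contains the point
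\[
\Bigl(r+\Delta,\ v-\Delta\,\frac{\oy(v)-F_s-2\eta}{\lambda}+O(\Delta^2),\ s+\Delta(F_s+2\eta)\Bigr),
\]
whose second coordinate is at most $v$.

As $\eta$ is arbitrarily small, the invariance theorem applies to $K'\cap\{v\le\nu_k\}$ in the open set $O_k\cap\{v<\ov\}$. If $v^*<\ov$, we start from $(0,v^*,0)$ and use the closedness of $K'$ at the end of each phase. We conclude that
\begin{equation}\label{eq:curve}
(r,v(r),s(r))\in K'\qquad\text{for all }r<\bar q .
\end{equation}

\medskip\noindent\emph{Step 4: The case $v^*=\ov$.}
If $V^*$ contains a point $(\ov,y)$ with $y>0$, then $\ov=\max u$ by convexity. By Assumption~\ref{ass}(ii), this point is then the only point of $V$ with first coordinate $\ov$.

Suppose first that $g^*=0$. Since $(\ov,0)\in V$, the previous remark gives $\oy(\ov)=0$. So $(v,s)\equiv(\ov,0)$, and the pooling equilibrium proves the theorem.

Suppose now that $g^*>0$. Then $(a^*,b^*)$ is the unique maximizer of $u$. It is a stage Nash equilibrium, so $(v^*,g^*)\in E^0_\delta$. As $a^*$ is not dominant, there are $a'\ne a^*$ and $b$ with $u(a',b)\ge u_b$. Uniqueness of the maximizer forces $u_b<v^*$. By \eqref{eq:gw}, we can fix $c$ with $c(g^*-\uw)>\Lambda$.

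For small $\varepsilon>0$, start from the pooling equilibrium at odds $\varepsilon$. Apply (T) $\lfloor\varepsilon/h\rfloor$ times, with these actions $a',b$ and with $m=ch$. At each step $v^*-O(\varepsilon)\le\xi\le x'\le v^*$. We can therefore take $(\xi,y)$ on the segment from $(v^*,g^*)$ to $\pi_\delta$. Then $y=g^*-O(\varepsilon)$, so the condition in (T) holds. The recursion \eqref{eq:pay} is now affine with step $h$, and converges as $\delta\to1$. We obtain
\[
z_\varepsilon=\bigl((1+c)\varepsilon,\ v^*-(1-e^{-\varepsilon})(v^*-u_b),\ O(\varepsilon)\bigr)\in K' .
\]
These points lie in $O_0\cap\{v<\ov\}$ and tend to $(0,v^*,0)$. By Step 3, the solutions starting from them stay in $K'$ while they stay in $O_0$. Continuous dependence on initial data and the closedness of $K'$ give \eqref{eq:curve} in the first phase. The later phases are covered by Step 3. Moreover, $v'(0)=-(g^*-\uw)/\lambda_0<0$, so $v(r)<\ov$ for $r>0$.

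\medskip\noindent\emph{Step 5: Conclusion.}
Fix $q>0$ and $0<r<\min\{q,\bar q\}$. Outside the constant case settled in Step 4, we have $v(r)\in(\uv,\ov)$. By \eqref{eq:curve} and (R), there are equilibria at odds exactly $q$ with payoffs tending to
\[
\bigl(v(r),\ s(r)+(q-r)\uy(v(r))\bigr).
\]
As $r\uparrow\min\{q,\bar q\}$, this pair tends to $(v(q),s(q))$. A diagonal argument gives equilibria that approach both lower bounds.

It remains to approach $\ov$. If $v^*=\ov$, the pooling equilibrium does so. Otherwise take $x\in(\max\{v^*,\uv\},\ov)$ and use \emph{immediate revelation}. The normal type plays some $a'\ne a^*$, and player 2 plays a myopic best reply. Whatever he does, $a'$ is followed by a point of $E^0_\delta$ with first coordinate $x$, and any action other than $a'$ and $a^*$ is followed by $\pi_\delta$. After $a^*$ the odds are zero. Player 2 then plays $b^*$ as long as $a^*$ is played, any other action leads to $\pi_\delta$, and the normal type responds optimally. This gives her at most $\max\{v^*,\uv\}+o(1)<x$. So the profile is an equilibrium, with payoff $x+o(1)$. Convexity of $E_\delta(q)$ completes the proof of Theorem~\ref{thm:main}.\qed

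\subsection{Proofs of the remaining results}

\begin{proof}[Proof of Proposition~\ref{prop:deg}]
Part (i) follows from Lemma~\ref{lem:step}(a) and the immediate revelation equilibria above, which do not require $v^*>\uv$.

For (ii), fix $\delta$ and let $c:=\min\{u_b-u(a,b):a\ne a^*,\ b\in B\}>0$. Call an equilibrium \emph{low} if $x\le v^*-hc$. Let $q_1$ be the infimum of the odds at which a low equilibrium exists, with $q_1=\infty$ if there are none.

Suppose that the normal type reveals herself with positive probability at some history. Revealing costs at least $hc$ in the current period and is followed by at most $v^*$. So her average continuation payoff after $a^*$ is at most $v^*-hc$. The new odds are therefore positive and carry a low equilibrium, so they are at least $q_1$.

Take any equilibrium at odds $q$, and put $\varepsilon:=(q-q_1)^+$. By the above, whatever player 2 does, the normal type ever leaves $a^*$ with probability at most $\varepsilon/q$. Hence $|w^N-w^C|\le M\varepsilon/q$ for every strategy of player 2. Comparing his equilibrium strategy with always playing $b^*$ gives $g^*-w^C\le2M\varepsilon$.

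Since $v^*=\max u$, we have $g^*-g_b\ge\lambda_0(v^*-u_b)$ for all $b$. The normal type can imitate the commitment type, so
\[
\lambda_0(v^*-x)\le g^*-w^C\le2M(q-q_1)^+ .
\]
If $q_1$ were finite, this would fail for low equilibria at odds close to $q_1$. Thus $q_1=\infty$, and $x=v^*=\ov$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Condition on the first signal, and let $\alpha$ be the normal type's first mixed action. After $a\in C$, play continues as a game with a single commitment type, at odds $q_a=p_N\alpha(a)/p_a$. These odds satisfy $\sum_ap_aq_a\le p_N$.

By \eqref{eq:unif}, Lemma~\ref{lem:step}(a) and Proposition~\ref{prop:deg}(ii), playing $a$ gives the normal type at least $\varphi_a(q_a)-o(1)$, uniformly in $q_a$. This includes $q_a=0$, where she can either imitate or reveal herself. As each $\varphi_a$ is nonincreasing, her payoff is at least $\varphi-o(1)$. It is at most $\ov+O(h)$, by Lemma~\ref{lem:step}(a) and $E^0_\delta\subset V^*$. If $\varphi=\ov$ this proves the theorem, because sequential equilibria of discounted games with finitely many actions and types exist \cite{FL83}.

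Otherwise let $x\in(\varphi,\ov)$. By continuity, there are $q_a>0$ with $\sum_ap_aq_a=p_N$ and $\varphi_a(q_a)<x$ for all $a\in C$. Let the normal type play $a\in C$ with probability $p_aq_a/p_N$. Let player 2 play a myopic best reply $b$ to the overall distribution of her first action. After $a\in C$, whatever he did, continue with an equilibrium at odds $q_a$ that gives the normal type exactly $(x-hu(a,b))/\delta$. For $\delta$ near one it exists, by Theorem~\ref{thm:main}, Proposition~\ref{prop:deg}(i) and convexity. After $a\notin C$, continue with $\pi_\delta$. This is an equilibrium with payoff $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nash}]
Let $E_\delta(q)$ now denote the set of Nash equilibrium pairs, and replace $F_s$ by $0$. The proof of Lemma~\ref{lem:ode} applies with $s\equiv0$, so $v_N$ is well defined.

The proofs of Lemma~\ref{lem:step}(a) and of \eqref{eq:S}--\eqref{eq:y} use optimality only on the equilibrium path. They remain valid, for almost every first signal. In Section~\ref{a:lower}, consider only barriers with $s=0$. Then (B3) holds automatically by Lemma~\ref{lem:step}(a), and \eqref{eq:L} holds with $f=0$. Steps 1, 2, 4 and 5 do not otherwise use \eqref{eq:dev}, and they give $x\ge v_N(q)-o(1)$.

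For the construction, follow a deviation of player 2 in (P) by letting the normal type minmax him forever. His surplus is then at most $0$. So \eqref{eq:threat} is available at every point with $s\ge0$, and Step 3 of Section~\ref{a:constr} shows that $K'\cap\{s\ge0\}$ is invariant in $\{v<\ov\}$.

If $v^*=\ov$ and $g^*=0$, the solution is constant as before. If $v^*=\ov$ and $g^*>0$, start from the pooling pair $(v^*,\varepsilon g^*)$ at odds $\varepsilon$. Apply (P), with an action $b$ such that $u_b<v^*$, until the surplus is halved. This gives points $z_\varepsilon\in K'\cap\{s\ge0,\ v<\ov\}$ tending to $(0,v^*,0)$, whether or not $a^*$ is dominant. The rest of Steps 4 and 5 then applies, giving equilibria whose payoffs for the normal type approach $v_N(q)$ and $\ov$.
\end{proof}

\end{document}
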